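\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\les}{\lesssim}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Hl}[1]{H^{#1}_{\log}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The cubic NLS on $\T^2$ at logarithmic regularity]{Global well-posedness of the cubic nonlinear Schr\"odinger equation on $\T^2$ at logarithmic regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cubic nonlinear Schr\"odinger equation on the square torus is shown to be globally well-posed for data with $\sum_\xi\log(e+|\xi|)|\widehat{u_0}(\xi)|^2<\infty$. The mass is arbitrary in the defocusing case and below that of the ground state in the focusing case. This extends the theorems of Herr and Kwak, which require $H^s$ with $s>0$. The flow is Lipschitz on bounded sets, and the space is optimal: for any weaker regular weight, uniform continuity fails. The main tool is a bound for lattice parallelograms that are nearly rectangular and have a side in a narrow cone.
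\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\T^2=\R^2/(2\pi\Z)^2$. We study the mass-critical Cauchy problem
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\De u=\pm|u|^2u,\qquad u(0)=u_0,
\end{equation}
which is \emph{defocusing} for the sign $+$ and \emph{focusing} for the sign $-$. Let $Q$ be the ground state on $\R^2$, the positive radial decaying solution of $\De Q-Q+Q^3=0$.

On $\R^2$, Dodson \cite{Ddef,Dfoc} proved global well-posedness and scattering in $L^2$, assuming $\norm{u_0}_{L^2}<\norm Q_{L^2}$ in the focusing case. On $\T^2$, Bourgain \cite{B} obtained local well-posedness in $H^s$ for $s>0$. Herr and Kwak made this result global, first for small mass \cite{HK1} and then under Dodson's conditions on the mass \cite{HK2}. Strengthening a result of Kishimoto \cite{K}, they also showed that the flow is not uniformly continuous in $L^2(\T^2)$. The later work on mass-critical problems for other tori \cite{LSW} and in dimension one \cite{SY,D1} stays within the scale $H^s$, $s>0$.

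We locate the transition between $L^2$ and these spaces. For $\alpha\ge0$ define $\Hl\alpha(\T^2)$ by
\[
\norm\phi_{\Hl\alpha}^2=\sum_{\xi\in\Z^2}\log^{2\alpha}(e+|\xi|)\,|\widehat\phi(\xi)|^2 .
\]
Each of these spaces is strictly larger than $\bigcup_{s>0}H^s$.

\begin{thm}[GWP for defocusing NLS]\label{thm:def}
Let $\alpha\ge\frac12$. The defocusing \eqref{NLS} is globally well-posed in $\Hl\alpha(\T^2)$. For all $A,T>0$ there is $C=C(\alpha,A,T)$ such that any solutions $u,v$ whose data have $\Hl\alpha$-norm at most $A$ satisfy
\begin{equation}\label{eq:main}
\norm u_{L^4([-T,T]\times\T^2)}\le C,\qquad \sup_{|t|\le T}\norm{u(t)-v(t)}_{\Hl\alpha}\le C\norm{u_0-v_0}_{\Hl\alpha}.
\end{equation}
\end{thm}

\begin{thm}[GWP for focusing NLS]\label{thm:foc}
Let $\alpha\ge\frac12$ and $M<\norm Q_{L^2(\R^2)}$. The focusing \eqref{NLS} is globally well-posed for data in $\Hl\alpha(\T^2)$ with $\norm{u_0}_{L^2}\le M$. The bounds \eqref{eq:main} hold for such data with $C=C(\alpha,A,T,M)$.
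\end{thm}

Solutions are understood in the Duhamel sense. They are continuous in $\Hl\alpha$, belong locally in time to the space $Y^\alpha$ of Section \ref{sec:pre}, and are unique in that class. The mass threshold cannot be raised \cite{BGT}.

The linear estimate behind the $H^s$ theory is the following.

\begin{prop}[{\cite[Theorem 1.2]{HK1}}]\label{prop:HK}
If $\widehat\phi$ is supported in a finite set $S$ with $\#S\ge2$, then $\norm{e^{it\De}\phi}_{L^4([0,1/\log\#S]\times\T^2)}\les\norm\phi_{L^2}$.
\end{prop}

A solution living below frequency $N$ can thus be controlled for time $1/\log N$, during which its norm may be multiplied by a constant. In $H^s$ this multiplies $N$ by a constant, so the time steps have a divergent sum. In $\Hl\alpha$ it multiplies $\log N$ by a constant, and the sum converges. To reach all times we must show that mass moves slowly between distant frequencies. For this we prove a directional refinement of Proposition \ref{prop:HK}. Given a unit vector $e$, the \emph{cone} $\Ga(e,\theta)$ of \emph{aperture} $\theta$ consists of those $\eta\in\Z^2\setminus\{0\}$ for which $\R\eta$ and $\R e$ form an angle of at most $\theta$.

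\begin{thm}\label{thm:cone}
Let $\Ga$ be a cone of aperture $\theta\le100^{-25}$. Let $R\ge2$ satisfy $\log R\le\theta^{-1/25}$, and let $I$ be an interval with $\theta^{1/25}\le|I|\le1$. If the support of $\widehat\phi$ has diameter at most $R$, then
\[
\norm{P_\Ga(|e^{it\De}\phi|^2)}_{L^2(I\times\T^2)}^2\les\Big(|I|^{1/2}+|I|\,\frac{\log R}{\log(1/\theta)}\Big)\norm\phi_{L^2}^4 .
\]
\end{thm}

Without the Fourier projection $P_\Ga$, the corresponding factor is $1+|I|\log R$. The proof is an induction on scales in which the leading constant stays close to one. It uses the Fej\'er kernel and the Cauchy--Schwarz symmetrization of \cite{HK1,HK2}, but no incidence geometry. The closest argument we know is the recursion with coefficient one of Wang and Xiong \cite{WX}, which concerns thin parallelograms on irrational tori. Related bilinear estimates for separated frequencies, in general with a power loss, are in \cite{DPST,FSWW}.

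The exponent $\frac12$ is optimal. For a weight $w$, put $\norm\phi_{H^w}^2=\sum w(|\xi|)^2|\widehat\phi(\xi)|^2$.

\begin{thm}\label{thm:sharp}
Let $w:[0,\infty)\to[1,\infty)$ be nondecreasing with $w(2r)\les w(r)$, and assume $\liminf_{r\to\infty}w(r)^2/\log r=0$. For either sign and any $T,\epsilon>0$, the map $u_0\mapsto u\in C([0,T];H^w)$ is not uniformly continuous on the smooth functions in the $\epsilon$-ball of $H^w$.
\end{thm}

If the lower limit is positive, then $H^w\subset\Hl{1/2}$. Hence $\Hl{1/2}$ is the largest space of this kind in which the flow is uniformly continuous near the origin. In the scale $\Hl\alpha$, that property holds exactly for $\alpha\ge\frac12$. We do not decide whether the flow has a merely continuous extension to $\Hl\alpha$ for $\alpha<\frac12$. In particular, that question remains open for $L^2$.

\subsection*{Organisation of the paper}
Section \ref{sec:pre} collects function spaces, weights and known results. Section \ref{sec:cone} proves Theorem \ref{thm:cone} and its multilinear consequences. Theorems \ref{thm:def} and \ref{thm:foc} are proved in Section \ref{sec:GWP}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

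\subsection*{Logical structure}
The large data result of \cite{HK2} is used as an input, on single time steps and for frequency-truncated data. The passage from one step to the next rests on an almost monotonicity formula for a logarithmically weighted mass (Proposition \ref{prop:flux}). This is in the spirit of the $I$-method \cite{CKSTT} with a time-dependent cutoff \cite{CR}. Theorem \ref{thm:cone} controls the critical interaction in that formula, between one low and three high frequencies. Theorem \ref{thm:sharp} is independent of the rest and follows by rescaling an example from \cite{HK2}.

\section{Preliminaries}\label{sec:pre}

We write $\phi=\sum\widehat\phi(\xi)e^{i\xi\cdot x}$. The operator $P_S$ is the sharp Fourier projection onto $S$, and $P_{\le R}$ projects onto $|\xi|\le R$. For a function $m$ on $\Z^2$, we abbreviate $m(D)u$ to $mu$. The letter $I$ denotes a compact interval, and $\norm\cdot_p$ is the norm of $L^p(I\times\T^2)$.

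\subsection*{Function spaces}
For $a:I\to\mathbb C$, let $\norm a_{V^2}$ be the sum of $\sup|a|$ and the $2$-variation of $a$. Following \cite{HTT}, define $Y=Y(I)$ and $Y^\alpha$ by
\[
\norm u_Y^2=\sum_\xi\norm{e^{it|\xi|^2}\widehat u(t,\xi)}_{V^2}^2,\qquad \norm u_{Y^\alpha}=\norm{\log^\alpha(e+|D|)u}_Y .
\]
The norm of $Y$ dominates that of $L^\infty L^2$. Its square is additive over disjoint frequency sets, and $\norm{mu}_Y\le\sup|m|\,\norm u_Y$. We use two standard facts. First, the Duhamel integral $\mathcal If=\int_{t_0}^te^{i(t-s)\De}f(s)\,ds$ satisfies
\begin{equation}\label{eq:dual}
\norm{\mathcal If}_Y\les\sup\Big|\int_{I\times\T^2}f\bar z\Big|,
\end{equation}
where $z$ has bounded Fourier support and $\norm z_Y\le1$; see \cite[Proposition 2.11]{HTT}. Second, if $\norm u_Y\le1$, then for almost every $t$
\begin{equation}\label{eq:steps}
u=\sum_{n\ge0}u_n,\qquad\norm{u_n}_{L^\infty L^2}\les2^{-n},
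\end{equation}
where $u_n$ is a free solution on each of $O(4^n)$ intervals partitioning $I$, and $u_n$ inherits the Fourier support of $u$; see \cite[Proposition 2.5]{HHK}.

Let $R\ge2$ and $\gamma=1+|I|\log R$. Proposition \ref{prop:HK} and \eqref{eq:steps} give
\begin{equation}\label{eq:L4}
\norm{P_Su}_4\les\gamma^{1/4}\norm{P_Su}_Y\qquad\text{if }\operatorname{diam}S\les R .
\end{equation}
Decomposing into frequency squares of side $R$, we deduce
\begin{gather}
\norm{(P_{\le R}u)v}_2\les\gamma^{1/4}\norm{P_{\le R}u}_4\norm v_Y\les\gamma^{1/2}\norm u_Y\norm v_Y,\label{eq:bil1}\\
\norm{P_{\le R}(u\bar v)}_2\les\gamma^{1/2}\norm u_Y\norm v_Y.\label{eq:bil2}
\end{gather}

\begin{lem}\label{lem:transfer}
Let $\mathcal A\subset\Z^2$, and let $S_1,S_2$ be finite sets. Suppose that all $L^2$-normalized free solutions $u,v$ with Fourier supports in $S_1,S_2$ satisfy $\norm u_4,\norm v_4\le H$ and
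\[
\norm{P_{\mathcal A}(u\bar v)}_{L^2(I'\times\T^2)}^2\les|I'|^{1/2}+m|I'|+\epsilon^2\quad\text{for all intervals }I'\subset I.
\]
Then, for all $u,v\in Y$ with these Fourier supports,
\[
\norm{P_{\mathcal A}(u\bar v)}_2\les\big(|I|^{1/4}+(m|I|)^{1/2}+\epsilon^{1/2}H\big)\norm u_Y\norm v_Y .
\]
\end{lem}

\begin{proof}
Normalize $u,v$ and use \eqref{eq:steps}. The common refinement of the partitions of $u_n$ and $v_k$ has $O(4^{\max(n,k)})$ intervals. Hence
\[
\norm{P_{\mathcal A}(u_n\bar v_k)}_2\les2^{-n-k}\big(2^{\max(n,k)/2}|I|^{1/4}+(m|I|)^{1/2}\big)+\epsilon .
\]
Since $\norm{u_n}_4\les2^{-n/2}H$, and likewise for $v_k$, the left side is also $O(2^{-(n+k)/2}H^2)$. We may therefore replace $\epsilon$ by the geometric mean $2^{-(n+k)/4}\epsilon^{1/2}H$ and sum.
\end{proof}

\subsection*{Modulations}
Fix a Schwartz function $\chi$ with $\int\chi=1$ and $\operatorname{supp}\widehat\chi\subset[-1,1]$. Extend $u\in Y(I)$ by zero. For a threshold $\Omega>0$, put
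\[
u^\flat(t)=\int\Omega\chi(\Omega s)\,e^{is\De}u(t-s)\,ds,\qquad u^\sharp=u-u^\flat .
\]
Thus $u^\flat$ is an average of elements of $Y(I+s)$ with the same norm as $u$. By Minkowski's inequality, our bilinear $L^2$ bounds in terms of $Y$-norms remain valid on $\R\times\T^2$ when factors are replaced by their $\flat$-parts.

The inequality $\norm{a(\cdot-s)-a}_{L^2(\R)}^2\les|s|\norm a_{V^2}^2$ gives $\norm{u^\sharp}_{L^2}\les\Omega^{-1/2}\norm u_Y$. If $u=P_{\le R}u$, Bernstein's inequality now yields
\begin{equation}\label{eq:mod}
\norm{u^\sharp v}_{L^2}+\norm{uv^\sharp}_{L^2}\les R\,\Omega^{-1/2}\norm u_Y\norm v_Y,
\end{equation}
and the unmarked factors may carry a $\flat$.

By \emph{splitting} $\int u_1\bar u_2u_3\bar u_4$ \emph{at} $\Omega$, we mean writing it as the integral with all factors $\flat$, plus four integrals having exactly one factor $\sharp$. Only frequencies with $\xi_1+\xi_3=\xi_2+\xi_4$ and
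\begin{equation}\label{eq:res}
\big||\xi_1|^2-|\xi_2|^2+|\xi_3|^2-|\xi_4|^2\big|=2|(\xi_2-\xi_1)\cdot(\xi_4-\xi_1)|\le4\Omega
\end{equation}
contribute to the first integral.

\subsection*{Weights}
For $N\ge2$ set
\[
\mu_N(\xi)=\log\Big(1+\frac{|\xi|^2}{N^2}\Big),\qquad \nu_N(\xi)=\frac{|\xi|^2}{N^2+|\xi|^2}=1-e^{-\mu_N(\xi)},
\]
and $E_N(\phi)=\sum\mu_N|\widehat\phi|^2$, $D_N(\phi)=\sum\nu_N|\widehat\phi|^2$. We have $\mu_N=2\int_N^\infty\nu_K\,dK/K$, and $\nu_K$ decreases in $K$. Therefore
\begin{equation}\label{eq:shift}
E_{N'}(\phi)+2\log(N'/N)\,D_{N'}(\phi)\le E_N(\phi)\le2\norm\phi_{\Hl{1/2}}^2\qquad(N'\ge N).
\end{equation}

Call $w\ge0$ a \emph{difference weight} if $w(\xi)^2=\int_{\R^2}|e^{i\xi\cdot y}-1|^2d\sigma(y)$ for a positive measure $\sigma$. In this case
\begin{equation}\label{eq:diff}
\norm{wu}_Y^2=\int\norm{u(\cdot,\cdot+y)-u}_Y^2\,d\sigma(y).
\end{equation}
Gaussian measures show that $(1-e^{-s|\xi|^2})^{1/2}$ is a difference weight. Since $\nu_N=\int_0^\infty(1-e^{-s|\xi|^2})N^2e^{-sN^2}ds$, so are $\nu_N^{1/2}$, $\mu_N^{1/2}$ and
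\[
w_\alpha=\Big(\int_2^\infty\nu_K\,(\log K)^{2\alpha-1}\frac{dK}K\Big)^{1/2}.
\]
For $\alpha\ge\frac12$ we have $1+w_\alpha(\xi)\sim_\alpha\log^\alpha(e+|\xi|)$.

\subsection*{Smooth solutions}
Call $M>0$ \emph{admissible} if the equation is defocusing, or if it is focusing and $M<\norm Q_{L^2}$. The following is contained in Theorems 1.1 and 1.2 of \cite{HK2} and in the refined bound that ends their proof in \cite[Section 7.4]{HK2}.

\begin{prop}[\cite{HK2}]\label{prop:large}
Let $M$ be admissible. Smooth data with $\norm{v_0}_{L^2}\le M$ have global smooth solutions, which conserve mass and satisfy
\[
\norm v_{L^4([0,T]\times\T^2)}\les_M1+\big((2^{C_MT}-1)\log(2+\norm{v_0}_{H^1})\big)^{1/4}.
\]
In particular, if $v_0=P_{\le N^2}v_0$ and $N\ge3$, then $\norm v_{L^4([0,1/\log N]\times\T^2)}\les_M1$.
\end{prop}

\section{Proof of Theorem \ref{thm:cone} and multilinear estimates}\label{sec:cone}

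\subsection{Counting parallelograms}
Fix an integer $L\ge1$ and let $k(\tau)=(1-|\tau|/L)_+$. For $\mathcal A\subset\Z^2$ and finitely supported $F_j\ge0$, define
\[
\La_{\mathcal A}(F_1,F_2,F_3,F_4)=\sum_{\eta\in\mathcal A}\sum_{\xi,\zeta\in\Z^2}k(\eta\cdot\zeta)F_1(\xi)F_2(\xi+\eta)F_3(\xi+\eta+\zeta)F_4(\xi+\zeta).
\]
We write $\La_{\mathcal A}(F)$ when all four arguments equal $F$. The Fej\'er kernel $\mathcal K(s)=\sum k(\tau)e^{i\tau s}$ is nonnegative, so $k(\eta\cdot(\xi'-\xi))$ is positive semidefinite in $\xi,\xi'$. Hence
\begin{equation}\label{eq:CS}
\La_{\mathcal A}(F_1,F_2,F_3,F_4)^2\le\La_{\mathcal A}(F_1,F_2,F_2,F_1)\,\La_{\mathcal A}(F_4,F_3,F_3,F_4).
\end{equation}
Also $\mathcal K(s)\gtrsim L$ for $|s|\le1/L$. Integrating over a period against $\mathcal K(2(t-t_*))$, where $t_*$ is the midpoint of $I$, gives
\begin{equation}\label{eq:Fejer}
\norm{P_{\mathcal A}(e^{it\De}g\,\overline{e^{it\De}f})}_2^2\les L^{-1}\La_{\mathcal A}(|\widehat f|,|\widehat g|,|\widehat g|,|\widehat f|)\qquad\text{if }|I|\le1/L.
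\end{equation}

\begin{lem}\label{lem:line}
If $\mathcal A\subset\Z^2\setminus\{0\}$ lies on a line through the origin, then $\La_{\mathcal A}(F)\les L^{1/2}\norm F_{\ell^2}^4$.
\end{lem}

\begin{proof}
Let $\mathcal A\subset\Z\omega$ with $\omega\in\Z^2$ primitive, and let $c(s)^2=\sum_{\xi\cdot\omega=s}F(\xi)^2$. Write $\eta=a\omega$, $b=\zeta\cdot\omega$ and $a'=a|\omega|^2$. Cauchy--Schwarz on the lines $\xi\cdot\omega=\mathrm{const}$ gives
\begin{align*}
\La_{\mathcal A}(F)&\le\sum_{|ab|<L}\sum_sc(s)c(s+a')c(s+b)c(s+a'+b)\\
&\le\sum_{|ab|<L}\sum_s\big(c(s)^2c(s+a'+b)^2+c(s+b)^2c(s+a')^2\big).
\end{align*}
Since $\min(|a|,|b|)\le L^{1/2}$, each value of $a'+b$, and each value of $a'-b$, arises from $O(L^{1/2})$ pairs $(a,b)$.
\end{proof}

Let $K(R,\theta)$ be the supremum of $\La_\Ga(F)$ over all cones $\Ga$ of aperture $\theta$ and all $F\ge0$ with $\norm F_{\ell^2}\le1$ and $\operatorname{diam}\operatorname{supp}F\le R$. It is nondecreasing in both variables.

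\begin{lem}\label{lem:step}
Let $P\ge100$ and $\theta R+L\le\rho/P\le R'$. For $\Ga=\Ga(e,\theta)$ and $F$ as above,
\[
\La_\Ga(F)\le\La_{\Ga\cap\{\rho/P\le|\eta|<R'\}}(F)+\frac{1+K(2\rho,\theta+2L/R')}{1-16/P}.
\]
\end{lem}

\begin{proof}
Put $\Ga'=\Ga\setminus\{\rho/P\le|\eta|<R'\}$ and $K=K(2\rho,\theta+2L/R')$. Take a grid of squares of side $\rho$ with axes $e,e^\perp$, translated uniformly at random. Delete from the support of $F$ all points within distance $\rho/P$ of a grid line. A given point is deleted with probability at most $4/P$. So, for some position of the grid, the remaining function $\widetilde F$ satisfies
\[
\La_{\Ga'}(\widetilde F)\ge(1-16/P)\La_{\Ga'}(F).
\]
Let $F_{ab}$ be the restriction of $\widetilde F$ to the square in column $a$ and row $b$, where columns are indexed by the $e$-coordinate. Put $c_{ab}=\norm{F_{ab}}_{\ell^2}$.

In a contributing parallelogram, $|\eta|,|\zeta|\le R$ and $|\eta\cdot\zeta|<L\le L|\eta|$. Thus $|\eta\cdot e^\perp|\le\theta R$ and $|\zeta\cdot e|\le L+\theta R$. Both are at most $\rho/P$, so the sides $\eta$ stay in a row and the sides $\zeta$ stay in a column. Consequently
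\[
\La_{\Ga'}(\widetilde F)=\sum_{a,a',b,b'}\La_{\Ga'}(F_{ab},F_{a'b},F_{a'b'},F_{ab'}).
\]
We claim that
\begin{equation}\label{eq:claim}
\La_{\Ga'}(F_{ab},F_{a'b},F_{a'b},F_{ab})\le(1+K)\,c_{ab}^2c_{a'b}^2 .
\end{equation}
For $a=a'$ this follows from the definition of $K$. If $a\ne a'$, every contributing $\eta$ has $|\eta|>\rho/P$, and hence $|\eta|\ge R'$. The terms with $\zeta=0$ sum to at most $c_{ab}^2c_{a'b}^2$. For $\zeta\ne0$ we have $|\eta\cdot\zeta|\le(L/R')|\eta||\zeta|$, which forces $\zeta\in\Ga''=\Ga(e^\perp,\theta+2L/R')$. Exchanging the roles of $\eta$ and $\zeta$ and using \eqref{eq:CS}, we bound these terms by
\[
\La_{\Ga''}(F_{ab},F_{ab},F_{a'b},F_{a'b})\le\La_{\Ga''}(F_{ab})^{1/2}\La_{\Ga''}(F_{a'b})^{1/2}\le Kc_{ab}^2c_{a'b}^2 .
\]
This proves \eqref{eq:claim}. Applying \eqref{eq:CS} once more,
\[
\La_{\Ga'}(\widetilde F)\le(1+K)\sum_{a,a',b,b'}c_{ab}c_{a'b}c_{a'b'}c_{ab'}\le(1+K)\Big(\sum_{a,b}c_{ab}^2\Big)^2\le1+K.\qedhere
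\]
\end{proof}

\begin{prop}\label{prop:count}
If $P\ge100$, $R\ge2$ and $L,\log R\le P$, then
\[
K(R,P^{-25})\les L^{1/2}+\frac{\log R}{\log P}.
\]
\end{prop}

\begin{proof}
Let $R_j=(2/P)^jR$, and let $n$ be the first index with $R_n\le P^{28}$. Then $n\les1+\log R/\log P\les P$. Put $\theta_0=P^{-25}$ and $\theta_{j+1}=\theta_j+2LP^2/R_j$. Summing a geometric series shows that $\theta_j\le4P^{-25}$ for $j\le n$.

For $j<n$, Lemma \ref{lem:step} applies with $\rho=R_j/P$ and $R'=\rho/P$. Its first term vanishes, and
\[
K(R_j,\theta_j)\le(1-16/P)^{-1}\big(1+K(R_{j+1},\theta_{j+1})\big).
\]
As $(1-16/P)^{-n}\les1$, we obtain $K(R,P^{-25})\les n+K(P^{28},4P^{-25})$.

To estimate the last quantity, use Lemma \ref{lem:step} with $\rho=P^5$ and $R'=P^{12}$. Two vectors of length at most $r$ in a cone of aperture $\theta$ have determinant at most $2\theta r^2$ in modulus. Being integer vectors, they are collinear if $2\theta r^2<1$. This holds for $(\theta,r)=(4P^{-25},P^{12})$ and for $(\theta,r)=(3P^{-11},2P^5)$. Both terms in Lemma \ref{lem:step} are therefore $O(L^{1/2})$ by Lemma \ref{lem:line}.
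\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Combine \eqref{eq:Fejer} and Proposition \ref{prop:count} with $P=\theta^{-1/25}$ and $L=\lfloor1/|I|\rfloor$.
\end{proof}

\subsection{Multilinear consequences}
In this subsection, $J$ exceeds a large absolute constant and $|I|\le1/J$.

\begin{lem}\label{lem:far}
Let $R$ be large. If $u=P_{\le R}u$ and $P_{\le R^8}v=0$, then $\norm{uv}_2\les\norm u_Y\norm v_Y$.
\end{lem}

\begin{proof}
By orthogonality, we may assume that $\widehat v$ is supported in a square of side $R$ containing a point $\xi_0$ with $|\xi_0|>R^8$. By Lemma \ref{lem:transfer} with $m=\epsilon=0$, it suffices to prove $\norm{uv}_{L^2(I'\times\T^2)}^2\les|I'|^{1/2}$ for normalized free solutions.

For $|I'|\le R^{-4}$ this follows from Bernstein's inequality. Otherwise take $L=\lfloor1/|I'|\rfloor\le R^4$, and let $F,G$ be the moduli of the Fourier coefficients of $u,v$. By \eqref{eq:Fejer} and the symmetry between $\eta$ and $\zeta$, it is enough to show $\La_{\Z^2}(F,F,G,G)\les L^{1/2}$. The terms with $\eta=0$ contribute $O(1)$. The other contributing $\eta$ satisfy $|\eta|\le2R$ and $|\eta\cdot\xi_0|\les R^4$. They lie in a cone of aperture $O(R^{-4})$, and so they are collinear. Now use \eqref{eq:CS} and Lemma \ref{lem:line}.
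\end{proof}

\begin{lem}\label{lem:coneY}
Let $R\ge2$, and let $\Ga$ be a cone of aperture $\theta\le(J+\log R)^{-100}$. Then
\[
\norm{P_\Ga P_{\le R}(u\bar v)}_2^2\les\Big(J^{-1/2}+\frac{\log R}{J\log(1/\theta)}\Big)\norm u_Y^2\norm v_Y^2 .
\]
\end{lem}

\begin{proof}
Decompose $u,v$ into frequency squares of side $R$. Only neighbouring squares interact, so we may assume that both Fourier supports lie in one set of diameter $O(R)$. Put $P=\theta^{-1/25}\ge(J+\log R)^4$ and $m=\log R/\log P$.

Consider normalized free solutions and an interval $I'\subset I$, and take $L=\lfloor\min(1/|I'|,P)\rfloor$. We use \eqref{eq:Fejer}, the inequality $\La_\Ga(F,G,G,F)\le\La_\Ga(F+G)$, and Proposition \ref{prop:count}. They give
\[
\norm{P_\Ga(u\bar v)}_{L^2(I'\times\T^2)}^2\les L^{-1/2}+m/L\les|I'|^{1/2}+m|I'|+P^{-1/2}.
\]
Apply Lemma \ref{lem:transfer} with $\epsilon=P^{-1/4}$ and, by \eqref{eq:L4}, $H\les P^{1/16}$. Then $\epsilon^{1/2}H\les P^{-1/16}\le J^{-1/4}$, and the claim follows.
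\end{proof}

\begin{prop}\label{prop:lhhh}
Let $2\le R\le\theta R'$ and $\theta\le(J+\log R')^{-300}$. Suppose that $u_1$, $u_2$ and $u_4$ have Fourier supports in $|\xi|\le R$, $R/\theta<|\xi|\le R'$ and $|\xi|>R/\theta$, respectively. Then, for every $u_3$,
\[
\Big|\int_{I\times\T^2}u_1\bar u_2u_3\bar u_4\Big|\les\Big(J^{-1/2}+\frac{\log R'}{J\log(1/\theta)}\Big)\prod_{j=1}^4\norm{u_j}_Y .
\]
\end{prop}

\begin{proof}
Normalize the four functions, and denote the factor in parentheses by $\beta$. Split the integral at $\Omega=R^2/\theta$, so that \eqref{eq:mod} gains $\theta^{1/2}$.

If $\sharp$ falls on $u_1$ or $u_2$, apply \eqref{eq:mod} to these two factors. Their product has frequencies at most $2R'$, so \eqref{eq:bil2} applies to the other two. If $\sharp$ falls on $u_3$ or $u_4$, pair that factor with $u_1$, and apply \eqref{eq:bil1} to the remaining pair, which contains $u_2$. In all cases the contribution is $O((\theta\log R')^{1/2})=O(J^{-1/2})$.

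In the term with all factors $\flat$, \eqref{eq:res} implies
\[
|\xi_2\cdot\xi_4|\les R(|\xi_2|+|\xi_4|)+R^2/\theta\les\theta|\xi_2||\xi_4|.
\]
Partition the plane into sectors $S$ of angle $\sim\theta$. If $\xi_2\in S$, then $\xi_4$ lies in one of $O(1)$ sectors $S'$, and conversely. We write $S\sim S'$ for these pairs. The frequencies of $u_1^\flat\overline{P_Su_2^\flat}$ have modulus at most $2R'$ and lie in a cone $\Ga_S$ of aperture $\theta^{1/2}$. By Lemma \ref{lem:coneY}, the term is at most
\begin{multline*}
\sum_{S\sim S'}\norm{P_{\Ga_S}P_{\le2R'}(u_1^\flat\overline{P_Su_2^\flat})}_{L^2}\norm{P_{\Ga_S}P_{\le2R'}(u_3^\flat\overline{P_{S'}u_4^\flat})}_{L^2}\\
\les\beta\sum_{S\sim S'}\norm{P_Su_2}_Y\norm{P_{S'}u_4}_Y\les\beta.\qedhere
\end{multline*}
\end{proof}

\section{Global well-posedness of \eqref{NLS}}\label{sec:GWP}

In the next two subsections $N$ is large, and
\[
J=\log N,\qquad\mu=\mu_N,\qquad I=[t_0,t_1],\qquad|I|\le1/J.
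\]

\subsection{One time step}
Define $\mathcal S(u)=\norm u_4+J^{-1/2}\norm{\mu^{1/2}u}_Y$.

\begin{lem}\label{lem:crit}
We have
\begin{equation}\label{eq:crit}
\mathcal S(u)\les\norm u_Y+J^{-1/2}\norm{\mu^{1/2}u}_Y,\qquad\norm{uz}_2\les\mathcal S(u)\norm z_Y .
\end{equation}
\end{lem}

\begin{proof}
Let $u^0=P_{\le N^2}u$. For $i\ge1$, let $u^i$ be the part of $u$ in $N^{2^i}<|\xi|\le N^{2^{i+1}}$, where $\mu\ge2^iJ$. Decompose $z$ in the same way. Then
\[
\sigma^2:=\sum_{i\ge1}2^i\norm{u^i}_Y^2\le J^{-1}\norm{\mu^{1/2}u}_Y^2 .
\]
By \eqref{eq:L4}, $\norm{u^i}_4\les2^{i/4}\norm{u^i}_Y$, so $\norm{u-u^0}_4\les\sigma$. This gives the first inequality, and also $\norm{u^0}_4\les\mathcal S(u)$. Hence $\norm{u^0z}_2\les\mathcal S(u)\norm z_Y$ by \eqref{eq:bil1}.

For $i\ge1$, use Lemma \ref{lem:far} on $u^i\sum_{j\ge i+4}z^j$, and \eqref{eq:bil1} on $u^iz^j$ for $j\le i+3$. With Schur's test we obtain
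\[
\norm{(u-u^0)z}_2\les\sum_{i\ge1}\norm{u^i}_Y\norm z_Y+\sum_{i\ge1}\sum_{j\le i+3}2^{(j-i)/2}\,2^{i/2}\norm{u^i}_Y\norm{z^j}_Y\les\sigma\norm z_Y.\qedhere
\]
\end{proof}

By \eqref{eq:dual} and \eqref{eq:crit}, for any labelling $\{i,j,k\}=\{1,2,3\}$,
\begin{equation}\label{eq:tri}
\norm{\mathcal I(u_1\bar u_2u_3)}_Y\les\mathcal S(u_i)\mathcal S(u_j)\norm{u_k}_Y .
\end{equation}
The functional $\mathcal S$ is invariant under spatial translations. Thus \eqref{eq:diff} and the Leibniz rule for differences give, for every difference weight $w$,
\begin{equation}\label{eq:triw}
\norm{w\,\mathcal I(u_1\bar u_2u_3)}_Y\les\sum_{\{i,j,k\}=\{1,2,3\}}\mathcal S(u_i)\mathcal S(u_j)\norm{wu_k}_Y .
\end{equation}

\begin{lem}\label{lem:lip}
Let $A_0,B\ge1$ and $N\ge N_0(A_0,B)$. Let $u,v$ be smooth solutions on $I$ with $\norm u_4,\norm v_4\le A_0$ and $E_N(u(t_0)),E_N(v(t_0))\le B$. For $w\in\{1,\nu_N^{1/2},\mu^{1/2},w_\alpha\}$,
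\begin{equation}\label{eq:persist}
\norm{wu}_Y\les_{A_0}\norm{wu(t_0)}_{L^2},\qquad\norm{u-v}_Y\les_{A_0}\norm{u(t_0)-v(t_0)}_{L^2}.
\end{equation}
For $\alpha\ge\frac12$ we also have $\norm{u-v}_{Y^\alpha}\le C\norm{u(t_0)-v(t_0)}_{\Hl\alpha}$, where $C$ depends only on $A_0$, $\alpha$ and an upper bound for the $\Hl\alpha$-norms of $u(t_0),v(t_0)$.
\end{lem}

\begin{proof}
Let $\delta$ be a small absolute constant. Divide $I$ into $O_{A_0}(1)$ intervals on which both $L^4$-norms are at most $\delta$. It suffices to treat one such interval and iterate; the iteration multiplies $B$ by a constant depending on $A_0$.

The function $x(t)=\norm{\mu^{1/2}u}_{Y([t_0,t])}$ is continuous, and $x(t_0)\les B^{1/2}$. By \eqref{eq:triw},
\[
x\les B^{1/2}+(\delta+J^{-1/2}x)^2x .
\]
For large $N$, continuity gives $x\les B^{1/2}$, and the same holds for $v$. Thus $\mathcal S(u),\mathcal S(v)\le2\delta$. Now \eqref{eq:persist} follows from \eqref{eq:tri} and \eqref{eq:triw} by absorption.

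For $f=u-v$, \eqref{eq:triw} yields after absorption
\[
\norm{wf}_Y\les\norm{wf(t_0)}_{L^2}+\mathcal S(f)\big(\norm{wu}_Y+\norm{wv}_Y\big).
\]
Take $w=\mu^{1/2}$ first, and insert the result into the first inequality of \eqref{eq:crit}. Since $B/J$ is small, we get $\mathcal S(f)\les\norm{f(t_0)}_{\Hl{1/2}}$. The choice $w=w_\alpha$ then proves the last assertion.
\end{proof}

\begin{lem}\label{lem:L4}
Let $M$ be admissible, $B\ge1$ and $N\ge N_0(M,B)$. If $u$ is a smooth solution with $\norm{u(t_0)}_{L^2}\le M$ and $E_N(u(t_0))\le B$, then $\norm u_4\les_M1$.
\end{lem}

\begin{proof}
Let $v$ be the solution with $v(t_0)=P_{\le N^2}u(t_0)$. Proposition \ref{prop:large} gives $\norm v_4\le A_0=A_0(M)$. Moreover, $E_N(v(t_0))\le B$ and $\norm{u(t_0)-v(t_0)}_{L^2}^2\les B/J$.

Consider an interval $[t_0,t]\subset I$ on which $\norm u_4\le A_0+1$. There, \eqref{eq:persist} and \eqref{eq:crit} imply $\norm{u-v}_4\les_M(B/J)^{1/2}$. For large $N$ this improves the bound to $\norm u_4\le A_0+\frac12$. The lemma follows by continuity in $t$.
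\end{proof}

\subsection{The flux estimate}
Lemma \ref{lem:lip} allows $E_N$ to grow by a constant factor in each step. The actual growth is much smaller.

\begin{prop}\label{prop:flux}
Let $M$ be admissible, $B\ge1$ and $\epsilon>0$. There are $C_1\ge1$ and $N_0$ such that, for $N\ge N_0$, every smooth solution with $\norm{u(t_0)}_{L^2}\le M$ and $E_N(u(t_0))\le B$ satisfies
\[
E_N(u(t_1))\le E_N(u(t_0))+C_1(\log J)\,D_N(u(t_0))+\frac\epsilon J .
\]
\end{prop}

\begin{proof}
Let $q\ge4$ be an integer, to be chosen at the end, and let $N$ be large in terms of $M,B,q$. Implicit constants may depend on $M$, but not on $B$ or $q$.

The set $\{\mu\le a\}$ is the ball of radius $\rho(a)=N(e^a-1)^{1/2}$, and
\begin{equation}\label{eq:rho}
\rho(a-d)\le e^{-d/2}\rho(a),\qquad\log\rho(a)\le J+a/2 .
\end{equation}
Let $u_{\le a}$ and $u_{>a}$ be the parts of $u$ in $\{\mu\le a\}$ and $\{\mu>a\}$. Put $\tau(a)=\norm{u_{>a}}_Y$ and $D=D_N(u(t_0))$. Lemmas \ref{lem:lip} and \ref{lem:L4} give
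\[
\norm u_Y\les1,\qquad\norm{\nu_N^{1/2}u}_Y^2\les D,\qquad\int_0^\infty\tau(a)^2da=\norm{\mu^{1/2}u}_Y^2\les B .
\]
Set $a_0=1000\,q\log J$ and $\D=\{2^ja_0:j\ge0\}$. Since $\tau$ is nonincreasing,
\begin{equation}\label{eq:tau}
\sup_{a\in\D}\tau(a/2)^2\les D,\qquad\sum_{a\in\D}a\,\tau(a/2)^2\les B .
\end{equation}

For a real multiplier $m$, the equation gives
\[
\Phi(m):=\sum_\xi m(\xi)\big(|\widehat u(t_1,\xi)|^2-|\widehat u(t_0,\xi)|^2\big)=\pm\frac1{2\pi^2}\Im\int_{I\times\T^2}|u|^2u\,\overline{mu}.
\]
We need an upper bound for $\Phi(\mu)$. For $a\in\D$, put $d=a/q$, and call $c=a,a+d,\dots,2a-d$ the \emph{cuts} belonging to $a$. With $m_c=\min((\mu-c)_+,d)$,
\[
\mu=\min(\mu,a_0)+\sum_cm_c .
\]
As $\min(\mu,a_0)\les a_0\nu_N$, we have at once
\begin{equation}\label{eq:f0}
\Phi(\min(\mu,a_0))\les a_0\norm{\nu_N^{1/2}u}_Y^2\les q(\log J)D .
\end{equation}

Fix a cut $c$ belonging to $a$. Write $u=l+h$ with $l=u_{\le c-d}$, and let $R=\rho(c-d)$. Then $m_cu=m_ch$, and
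\[
|u|^2u=|l|^2l+\big(2|l|^2h+l^2\bar h\big)+\big(2|h|^2l+h^2\bar l\big)+|h|^2h .
\]
The term $|l|^2l$ does not contribute, because $m_c$ vanishes for $|\xi|\le\rho(c)$ and $3R<\rho(c)$.

\smallskip\noindent\emph{Step 1: two low factors.}
Decompose $h$ into pieces $h_C$ on frequency squares of side $R$. Only pairs $C,C'$ at distance $O(R)$ contribute to
\[
2i\Im\int|l|^2h\,\overline{m_ch}=\sum_{C,C'}\int|l|^2\big(h_C\,\overline{m_ch_{C'}}-(m_ch_C)\,\overline{h_{C'}}\big).
\]
Each summand is unchanged if a real constant is subtracted from $m_c$. Since $|\nabla m_c|\le2/\rho(c)$, the oscillation of $m_c$ on $C\cup C'$ is $O(e^{-d/2})$. H\"older's inequality and \eqref{eq:L4} bound the sum by $O(ae^{-d/2}D)$.

Next, split $\int l\,\bar h\,l\,\overline{m_ch}$ at $\Omega=\rho(c)^2/10$. Here $|\xi_1|,|\xi_3|\le R$ and $|\xi_4|>\rho(c)$, so \eqref{eq:res} fails and the term with all factors $\flat$ vanishes. In the other terms, form two pairs, each consisting of a low and a high factor. Apply \eqref{eq:mod} to the pair containing $\sharp$, and \eqref{eq:bil1} to the other. The result is $O(a^2e^{-d/2}D)$.

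There are $q$ cuts for each $a=qd$, so the total over all cuts is
\begin{equation}\label{eq:f1}
\les q\sum_{a\in\D}a^2e^{-a/(2q)}D\les q^3D .
\end{equation}

\smallskip\noindent\emph{Step 2: a factor near the cut.}
It remains to consider the terms with at most one factor $l$. Write $l=l'+l''$ and $h=h'+h''$, where $l'=u_{\le c-2d}$ and $h''=u_{>c+d}$. Terms containing $l'$ are postponed to Step 3. The term with four factors $h''$ equals $d\int|h''|^4$, which is real and does not contribute. Each remaining term has a factor whose frequencies lie in the window
\[
W_c=\{c-2d<\mu\le c+d\}\subset\{a/2<\mu\le2a\}.
\]
Its other factors have frequencies in $\{\mu>a/2\}$. Put
\[
Z_a=\tau(a/2)+\sum_{b\in\D,\,b\ge a}(b/J)^{1/4}\tau(b/2).
\]
If $|n|\le1$ and $n$ is supported in $\{\mu>a/2\}$, then $\norm{nu}_4\les Z_a$. Indeed, apply \eqref{eq:L4} on $\{\mu\le J\}$ and on the shells $\{b/2<\mu\le b\}$ with $b>J$.

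By H\"older's inequality, the present terms are $O\big(d(1+a/J)^{1/4}\norm{P_{W_c}u}_YZ_a^3\big)$. The $q$ windows belonging to $a$ have bounded overlap, so $\sum_c\norm{P_{W_c}u}_Y\les q^{1/2}\tau(a/2)$. Together they contribute $O(q^{-1/2}aZ_a^4)$. By \eqref{eq:tau} and Young's inequality,
\[
\sum_{a\in\D}aZ_a^4\les BD+\frac1J\sum_{a\in\D}\Big(\sum_{b\ge a}(a/b)^{1/4}\,b^{1/2}\tau(b/2)\Big)^4\les BD+\frac{B^2}J .
\]
The total contribution of this step is therefore
\begin{equation}\label{eq:f2}
\les BD+q^{-1/2}B^2/J .
\end{equation}

\smallskip\noindent\emph{Step 3: one low factor.}
Up to conjugation and a constant, the remaining terms are $d\int l'\,\bar h_2h_3\bar h_4$, where each $h_j$ is $h$ or $d^{-1}m_ch$. Decompose $h_2$ and $h_4$ into blocks $\{b_-<\mu\le2b\}$, where $b\in\D$ and $b\ge a$. Here $b_-=c-d$ if $b=a$, and $b_-=b$ otherwise. In all cases
\[
b_-\ge b/2,\qquad b_--(c-2d)\ge b/q .
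\]
Group the terms according to the lower of the two blocks. By the symmetry between $h_2$ and $h_4$, it suffices to treat $h_2$ in the block $b$, and $h_4$ restricted either to $\{\mu>b_-\}$ or to $\{\mu>2b\}$.

We apply Proposition \ref{prop:lhhh} with $\theta=e^{-b/(2q)}$ and the radii $\theta\rho(b_-)$ and $\rho(2b)$. The condition on the support of $l'$ holds by \eqref{eq:rho}. The condition on $\theta$ follows from $b/(2q)\ge300\log(2J+b)$, which is true for all $b\ge a_0$ when $J$ is large. Taking $J\ge q^2$, we obtain the bound
\[
d\,\Big(J^{-1/2}+\frac{q(J+b)}{Jb}\Big)\tau(a/2)\tau(b/2)^2\les d\,\Big(J^{-1/2}+\frac qb\Big)\tau(a/2)\tau(b/2)^2 .
\]
Summing over the cuts belonging to $a$ replaces $d$ by $a$. By \eqref{eq:tau},
\[
\sum_{a\in\D,\,a\le b}a\,\tau(a/2)\les\min\big(bD^{1/2},(bB)^{1/2}\big).
\]
Use the first bound with $J^{-1/2}$ and the second with $q/b$, and sum over $b$. The total is
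\begin{equation}\label{eq:f3}
\les J^{-1/2}D^{1/2}B+qB^{1/2}D\les qBD+\frac{B^2}{qJ}.
\end{equation}

Adding \eqref{eq:f0}--\eqref{eq:f3}, we arrive at
\[
\Phi(\mu)\les(q\log J+q^3+qB)D+q^{-1/2}B^2/J .
\]
Choosing $q$ large in terms of $M,B,\epsilon$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:def} and Theorem \ref{thm:foc}}
By time reversal, we consider only $t\ge0$. Fix $\alpha\ge\frac12$, $A$, $T$ and an admissible $M$; in the defocusing case take $M=2\pi A$. Let $u$ be a smooth solution with $\norm{u_0}_{L^2}\le M$ and $\norm{u_0}_{\Hl\alpha}\le A$.

Let $C_1$ be given by Proposition \ref{prop:flux} for $B=2A^2+1$ and $\epsilon=1/(T+1)$. Take $J_0$ so large that all the preceding results apply for $N\ge e^{J_0}$, and that $J+C_1\log J\le J^2$ for $J\ge J_0$. Define
\[
J_{n+1}=J_n+C_1\log J_n,\qquad N_n=e^{J_n},\qquad t_0=0,\qquad t_{n+1}=t_n+1/J_{n+1}.
\]
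These sequences do not depend on $u$. Since $J_n=O(n\log n)$, we have $t_n\to\infty$. We claim that
\begin{equation}\label{eq:ind}
E_{N_n}(u(t_n))\le2A^2+\epsilon t_n
\end{equation}
up to the first $n$ with $t_n>T$.

For $n=0$ this follows from \eqref{eq:shift}. Suppose that it holds for some $n$ with $t_n\le T$. We have $2\log(N_{n+1}/N_n)\ge C_1\log J_{n+1}$, so \eqref{eq:shift} gives
\[
E_{N_{n+1}}(u(t_n))+C_1(\log J_{n+1})D_{N_{n+1}}(u(t_n))\le2A^2+\epsilon t_n\le B .
\]
Proposition \ref{prop:flux}, applied on $[t_n,t_{n+1}]$ with $N=N_{n+1}$, yields \eqref{eq:ind} for $n+1$.

Lemmas \ref{lem:L4} and \ref{lem:lip} thus apply on each of finitely many intervals covering $[0,T]$, and these intervals are the same for all solutions under consideration. Iterating them, we find that any two such smooth solutions satisfy
\[
\norm u_{L^4([0,T]\times\T^2)}+\norm u_{Y^\alpha([0,T])}\le C,\qquad\norm{u-v}_{Y^\alpha([0,T])}\le C\norm{u_0-v_0}_{\Hl\alpha},
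\]
with $C=C(\alpha,A,T,M)$.

For general $u_0\in\Hl\alpha$, the solutions with data $P_{\le n}u_0$ therefore form a Cauchy sequence in $Y^\alpha([0,T])$. They converge in $C([0,T];\Hl\alpha)$ and, by \eqref{eq:crit}, in $L^4$. The limit solves the Duhamel equation and satisfies \eqref{eq:main}.

Finally, let $u,v\in C([0,T];\Hl\alpha)\cap Y^\alpha([0,T])$ be solutions with the same data. Since $\mu_N\les\log(e+|\xi|)$ uniformly in $N$, we can choose $N$ so that $J^{-1/2}\norm{\mu^{1/2}u}_Y$ and $J^{-1/2}\norm{\mu^{1/2}v}_Y$ are small. By \eqref{eq:crit}, $u,v\in L^4$. Hence $[0,T]$ is a finite union of intervals of length at most $1/J$ on which $\mathcal S(u)$ and $\mathcal S(v)$ are small. On these intervals, \eqref{eq:tri} successively gives $u=v$. \qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

For dyadic $N$, let $u^{N,\lambda}$ be the solution of \eqref{NLS} with the datum $\lambda\phi^N$, where
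\[
\phi^N=N^{-1}\sum_{n\in\Z^2}e^{-|n|^2/N^2}e^{iN^{10}n\cdot x}.
\]
We use the following statement, which is \cite[Theorem 1.5]{HK2}. There is a real constant $c_0\ne0$ such that, for every small $\lambda>0$ and every $T_0>0$,
\begin{equation}\label{eq:example}
\lim_{N\to\infty}\ \sup_{0\le t\le T_0/\log N}\norm{u^{N,\lambda}(t)-\lambda e^{ic_0\lambda^2t\log N}e^{it\De}\phi^N}_{L^2}=0 .
\end{equation}

Fix a small $\lambda$ and $\delta\in(0,1)$, and put $\lambda'=(1+\delta)\lambda$. At the time
\[
s_N=\frac{\pi}{|c_0|(\lambda'^2-\lambda^2)\log N},
\]
the phase factors in \eqref{eq:example} for $\lambda$ and $\lambda'$ are opposite. A fixed proportion of the mass of $\phi^N$ lies in $|\xi|>N^{11}$. Consequently, for large $N$,
\begin{equation}\label{eq:apart}
\norm{(1-P_{\le N^{11}})\big(u^{N,\lambda}(s_N)-u^{N,\lambda'}(s_N)\big)}_{L^2}\gtrsim\lambda,
\end{equation}
with a constant independent of $\delta$.

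Let $r\to\infty$ along a sequence on which $w(r)^2/\log r\to0$. Choose dyadic $K$ and $N$ such that
\[
w(r)\le K<2w(r),\qquad r\le N^{11}/K\le2^{11}r .
\]
Then $K^2/\log N\to0$, and in particular $K$ divides $N^{10}$. By uniqueness, $u^{N,\lambda}$ is $2\pi N^{-10}$-periodic in each spatial variable. Therefore
\[
U^\lambda(t,x)=K^{-1}u^{N,\lambda}(t/K^2,x/K)
\]
is a smooth solution of \eqref{NLS} on $\T^2$, with $\widehat{U^\lambda}(t,\xi)=K^{-1}\widehat{u^{N,\lambda}}(t/K^2,K\xi)$.

The doubling property of $w$ and the Gaussian decay give $\norm{U^\lambda(0)}_{H^w}\les\lambda K^{-1}w(N^{11}/K)\les\lambda$. In the same way,
\[
\norm{U^\lambda(0)-U^{\lambda'}(0)}_{H^w}\les\delta\lambda .
\]
On the other hand, \eqref{eq:apart} shows that at the times $t=K^2s_N$, which tend to zero,
\[
\norm{U^\lambda(t)-U^{\lambda'}(t)}_{H^w}\gtrsim\lambda K^{-1}w(N^{11}/K)\gtrsim\lambda .
\]
Choose $\lambda$ so small that both data lie in the $\epsilon$-ball. Since $\delta$ is arbitrary, uniform continuity fails. \qed

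\end{document}
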